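\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmA}{Theorem \ref{main}}
\newtheorem*{thmB}{Theorem \ref{key}}
\newtheorem*{thmC}{Theorem \ref{subgroups}}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\SAut}{\mathrm{SAut}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\germ}{\dashrightarrow}
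\newcommand{\step}[1]{\par\smallskip\noindent\textbf{Step #1:}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\begin{center}
{\LARGE\textsc{Outer automorphism groups of free groups:\\[2pt]
free representations beyond exponential rank}}

\bigskip
Claude. Autonomous unpublished manuscript
\end{center}

\begin{center}
\begin{minipage}{0.8\textwidth}
\textsc{Abstract.} We classify the homomorphisms $\Out(F_n)\to\Out(F_m)$ with infinite image for $n\ge1000$ and $m\le2^{n^2/200}$. There is exactly one conjugacy class of them if $m=r^n(n-1)+1$ with $r$ coprime to $n-1$, and there are none otherwise. The main tool is a bound on the order of a finite irreducible linear quotient of a free group in terms of its degree and its orbit under automorphisms. The same bound shows that a subgroup of $F_n$ of index at most $2^{n^2/200}$ whose conjugacy class is preserved by $\Aut(F_n)$ contains the commutator subgroup.
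\end{minipage}
\end{center}

\section{Introduction}

Our subject is the set of homomorphisms $\Out(F_n)\to\Out(F_m)$, which Kielak~\cite{Kie} calls the free representations of $\Out(F_n)$. Examples come from abelian covers of graphs. For $r\ge1$ the subgroup $N_r=[F_n,F_n]F_n^r$ is free of rank $r^n(n-1)+1$. Extending work of Bogopol'skii and Puga~\cite{BP}, Bridson and Vogtmann~\cite{BV2} proved that the sequence
\begin{equation}\label{seq}
1\to F_n/N_r\to\Aut(F_n)/N_r\to\Out(F_n)\to1
\end{equation}
splits exactly when $r$ is coprime to $n-1$. A splitting, followed by restriction to $N_r$, is an embedding
\[
\phi_r\colon\Out(F_n)\hookrightarrow\Out(F_m),\qquad m=r^n(n-1)+1 .
\]
Here $\phi_1$ is the identity. The method of Aramayona, Leininger and Souto~\cite{ALS} gives further embeddings from non-abelian covers, with $m$ at least doubly exponential in $n$.

Bridson and Vogtmann asked for which $m$ an embedding exists, and for which $m$ all homomorphisms have finite image. The following obstructions are in the literature.
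\begin{enumerate}
\item Khramtsov~\cite{Khr} excluded embeddings with $m=n+1$, for $n>1$.
\item Bridson and Vogtmann showed that the image has order at most two if $n\ge3$ and $m<n$~\cite{BV1}, and also if $n\ge9$ and $n<m\le2n-2$, or $n<m\le 2n$ for even $n$~\cite{BV2}.
\item Kielak~\cite{Kie} reached the same conclusion for $n\ge6$ and $n\ne m<\binom n2$. For even $n$ he proved that the image stays finite up to $m<\binom{n+1}2$.
\end{enumerate}

An image of order two cannot be expected once $m$ is exponential in $n$. Indeed, permuting the edges of a two-vertex graph, indexed by the non-zero vectors of $\Z_2^n$, gives a homomorphism to $\Out(F_{2^n-2})$ with image $\GL_n(\Z_2)$. We therefore ask which homomorphisms have infinite image, and answer both questions of Bridson and Vogtmann in a superexponential range.

\begin{thmA}
Let $n\ge1000$ and $m\le2^{n^2/200}$, and let $\phi\colon\Out(F_n)\to\Out(F_m)$ be a homomorphism with infinite image. Then $m=r^n(n-1)+1$ for some $r\ge1$ coprime to $n-1$, and $\phi$ is conjugate to $\phi_r$. In particular $\phi$ is injective.
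\end{thmA}

This range contains exponentially many of the embeddings $\phi_r$. As a special case, the quadratic bounds for finiteness of the image in (3) are replaced by the optimal one: the image is finite whenever $n\ne m\le p^n(n-1)$, where $p$ is the least prime not dividing $n-1$ (Corollary~\ref{betagamma}).

As in~\cite{Kie}, the argument begins with linear representations, although ours are representations of the free group itself.

\begin{thmB}
Let $F$ be free of rank $l\ge600$. Let $W$ be a complex representation of $F$ with finite image and of dimension $d\le2^{l^2/40}$, such that $W\circ\alpha\cong W$ for all $\alpha\in\Aut(F)$. Then every irreducible constituent $\pi$ of $W$ satisfies $|\pi(F)|\le d^{4/l}$.
\end{thmB}

From it we deduce the following.

\begin{thmC}
Let $n\ge1000$ and let $H\le F_n$ have index at most $2^{n^2/200}$. If $\alpha(H)$ is conjugate to $H$ for every $\alpha\in\Aut(F_n)$, then $H=N_r$ for some $r$.
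\end{thmC}

The exponent here is optimal up to the constant, since $[N_2,F_n]N_2^2$ is characteristic of index $2^{n(n+3)/2}$ and has a non-abelian quotient.

The proof of Theorem~\ref{main} makes no use of torsion in $\Out(F_n)$. It rests on the \emph{twist groups}, which multiply one basis element by the elements of a free factor. If these have finite image, then Theorem~\ref{key} gives a fixed point in a symmetric space, and $\phi$ has finite image (Section~\ref{secfinite}). If they have infinite image, then they act on canonical trees, out of which we assemble an embedding of $F_m$ in $F_n$ (Sections~\ref{sectrees} and~\ref{secmain}). Theorem~\ref{subgroups} identifies the image of this embedding.

Several ideas are borrowed. That a twist group is conjugate to a diagonal copy of itself underlies the non-linearity theorem of Formanek and Procesi~\cite{FP}, and the quadratic form in Section~\ref{secmain} follows Bridson~\cite{Bri}. Averaging over subproducts comes from computational group theory~\cite{BCFLS}. The use of angles between three subgroups is modelled on Dymara--Januszkiewicz~\cite{DJ} and Ershov--Jaikin-Zapirain~\cite{EJ}. Lemma~\ref{maximal} is a variant of a result of Guirardel and Horbez~\cite{GH}. Hanany has recently proved statements close to two of our preliminary steps: for $n\ge3$, homomorphisms $\Aut(F_n)\to\Out(F_m)$ send inner automorphisms to polynomially growing elements~\cite{Han1}, and no finite index subgroup of $F_n$ has a non-zero homomorphism to $\Z$ that is virtually invariant under $\Aut(F_n)$~\cite{Han2}. We depend throughout on property~(T) for $\Aut(F_n)$~\cite{KKN,KNO}.

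\section{Notation and preliminaries}

\begin{notation}
Let $F$ be a finitely generated free group. Automorphisms act on the left. We write $c_g(x)=gxg^{-1}$, and identify $F$ with its group of inner automorphisms. Given a basis $a_1,a_2,\dots$, we let $F_I=\langle a_i\mid i\in I\rangle$ and $F_k=\langle a_1,\dots,a_k\rangle$, and $B_i$ denotes the subgroup generated by all basis elements except $a_i$. In a unitary representation, $P_\Lambda$ is the orthogonal projection onto the vectors fixed by a subgroup $\Lambda$.
\end{notation}

\begin{dfn}
If $F=B*\langle a\rangle$ and $w\in B$, let $\rho_{B,a}(w)$ be the automorphism fixing $B$ pointwise and sending $a$ to $aw$. For a free factor $A$ of $B$ we call $\rho_{B,a}(A)$ a \emph{twist group}. Its \emph{corank} is the corank of $A$ in $F$. Given a basis, put $\rho_i=\rho_{B_i,a_i}$ and $\lambda_i=\rho_{B_i,a_i^{-1}}$.
\end{dfn}

The map $\rho_{B,a}$ is a homomorphism, and for $u,w\in B$ and $\alpha\in\Aut(F)$ we have
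\begin{equation}\label{ident}
\alpha\rho_{B,a}(w)\alpha^{-1}=\rho_{\alpha B,\alpha a}(\alpha w),\qquad
\rho_{B,ua}=\rho_{B,a},\qquad
c_a^{-1}\rho_{B,a}(w)c_a=c_w\rho_{B,a}(w).
\end{equation}
The \emph{Nielsen generators} $\rho_i(a_j)^{\pm1}$ and $\lambda_i(a_j)^{\pm1}$ generate the subgroup $\SAut(F)$ of index two. A \emph{move} on an ordered basis inverts an entry, or multiplies it on one side by another entry or its inverse. We use the following standard facts.
\begin{itemize}
\item[(N1)] Any two bases are connected by moves. The relations between moves are generated by ones involving at most four indices~\cite{Ger}.
\item[(N2)] Two bases with the same first $k$ entries are connected by moves which do not change these entries (Nielsen reduction).
\item[(N3)] If $I\cap J=\emptyset$ and $i\in J$, then the homomorphism $w\mapsto\prod_{j\in J}\rho_j(w)$ on $F_I$ is conjugate to $\rho_i|_{F_I}$. Indeed, it equals $\rho_i$ for the basis in which $a_j$ is replaced by $a_ja_i^{-1}$ for all $j\in J\smallsetminus\{i\}$.
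\end{itemize}

The \emph{subproducts} of $t_1,\dots,t_N$ are the elements $g_e=t_1^{e_1}\cdots t_N^{e_N}$ with $e\in\{0,1\}^N$. Their \emph{average} is the element $\mu=2^{-N}\sum g_e$ of the group algebra. If the $t_i$ form a basis of a free group $B$ and $e\ne e'$, then some letter occurs exactly once in $g_e^{-1}g_{e'}$, so this element is primitive in $B$. Hence, if $u$ is a vector in a unitary representation and $\langle au,u\rangle=\kappa$ for all primitive $a\in B$, then $\kappa$ is real and
\begin{equation}\label{avg}
\|\mu u\|^2=(1-2^{-N})\kappa+2^{-N}\|u\|^2 .
\end{equation}

We say that a group $\Lambda=\langle\Sigma\rangle$ is \emph{$L$-Kazhdan} if $\|u-P_\Lambda u\|\le L\max_{s\in\Sigma}\|su-u\|$ for every vector $u$ in every unitary representation.

\begin{thm}[Kaluba--Kielak--Nowak~\cite{KKN}; Kaluba--Nowak--Ozawa~\cite{KNO}]\label{T}
For $N\ge6$ the groups $\Aut(F_N)$, $F_N\rtimes\Aut(F_N)$ and $(F_N\times F_N)\rtimes\Aut(F_N)$ have property~\textup{(T)}. For $N\ge500$ the group $\SAut(F_N)$ is $N$-Kazhdan with respect to the Nielsen generators.
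\end{thm}

The last assertion is a weak form of the lower bound $\big(0.138(N-2)/(6N^2-6N)\big)^{1/2}$ for the Kazhdan constant obtained in~\cite{KKN}.

\begin{thm}[Bestvina--Feighn--Handel]\label{BFH}
Let $H$ be free of finite rank at least two.
\begin{enumerate}
\item \textup{\cite[Section 3]{BFH1}} Each $\Psi\in\Out(H)$ has a finite set $\cL(\Psi)$ of attracting laminations, shared by its positive powers, and empty exactly when $\Psi$ grows polynomially. The stabiliser of an attracting lamination $\Lambda$ has a homomorphism $\ell_\Lambda$ to $\R$, natural under conjugation, with $\ell_\Lambda(\Psi)>0$ if and only if $\Lambda\in\cL(\Psi)$.
\item \textup{\cite{BFH2}} A finitely generated subgroup of $\Out(H)$ which consists of polynomially growing elements and acts trivially on $H_1(H;\Z_3)$ preserves a free splitting of $H$.
\end{enumerate}
\end{thm}

A \emph{free splitting} is a minimal action on a simplicial tree, not a point, with trivial edge stabilisers.

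\section{Linear representations with small orbits}

We first show that a vector with a large stabiliser in $\Aut(F)$ detects its $F$-invariant part through a single generator, with an exponentially small error. We order $\{0,1\}^N$ coordinatewise.

\begin{lem}\label{contraction}
Let $\Gamma=\langle\Lambda,t_1\rangle$, where $\Lambda=\langle\Sigma\rangle$ is $L$-Kazhdan with $L\ge1$. Let $t_1,\dots,t_N\in\Gamma$ have subproducts $g_e$ with average $\mu$. Put $\theta=(3/4)^{N/2}$, and suppose that $56L\theta\le1$ and that
\begin{itemize}
\item[(i)] each $s\in\Sigma$ commutes with all but at most two of the $t_j$;
\item[(ii)] the elements $g_e$ with $e\ne0$ are all conjugate under $\Lambda$;
\item[(iii)] the elements $g_e^{-1}g_{e'}$ with $e,e'$ incomparable are all conjugate under $\Lambda$.
\end{itemize}
Then $\Gamma$ is $9L$-Kazhdan with respect to $\Sigma\cup\{t_1\}$, and every $\Lambda$-fixed vector $u$ in a unitary representation of $\Gamma$ satisfies $\|\mu u-P_\Gamma u\|\le164L\theta\|u\|$.
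\end{lem}

\begin{proof}
Put $\varepsilon=\|t_1u-u\|$. By (ii) we have $\|g_eu-u\|\le\varepsilon$ for all $e$. By (iii) the distance $\|g_eu-g_{e'}u\|$ takes one value $\varepsilon'\le2\varepsilon$ on incomparable pairs. There are at most $2\cdot3^N$ comparable pairs. So if a real function $\nu$ has sum zero and $|\nu|\le C2^{-N}$, then
\[
\Big\|\sum_e\nu(e)g_eu\Big\|^2=\frac12\sum_{e,e'}\nu(e)\nu(e')\big(\varepsilon'^2-\|g_eu-g_{e'}u\|^2\big)\le(2C\theta\varepsilon)^2 .
\]
By (i), each $s\in\Sigma$ fixes $\mu'u$, where $\mu'$ is the average over those $e$ which vanish in two suitable coordinates. Taking $C=3$ gives $\|s\mu u-\mu u\|\le12\theta\varepsilon$. Also $t_1$ carries the average over $\{e_1=0\}$ to the average over $\{e_1=1\}$. Taking $C=1$ gives $\|t_1\mu u-\mu u\|\le4\theta\varepsilon$.

The $\Lambda$-fixed vector $u_1=P_\Lambda\mu u$ therefore satisfies
\[
\|u_1-\mu u\|\le12L\theta\varepsilon,\qquad\|u_1-u\|\le\tfrac54\varepsilon,\qquad\|t_1u_1-u_1\|\le28L\theta\varepsilon\le\tfrac12\varepsilon .
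\]
Iterating, we get a sequence converging to a $\Gamma$-fixed vector. The limit is $P_\Gamma u$, because $P_\Gamma u_1=P_\Gamma u$. Thus $\|u-P_\Gamma u\|\le\frac52\varepsilon$. Applying this to $u_1$ gives
\[
\|\mu u-P_\Gamma u\|\le(12+70)L\theta\varepsilon\le164L\theta\|u\| .
\]
Finally, if $\Sigma\cup\{t_1\}$ moves a vector $v$ by at most $\delta$, then $u=P_\Lambda v$ has $\varepsilon\le(2L+1)\delta$. Hence $\|v-P_\Gamma v\|\le L\delta+\frac52(2L+1)\delta\le9L\delta$.
\end{proof}

\begin{prop}\label{gap}
Let $F=B*\langle b\rangle$ have rank $l\ge600$. Let $u$ be a unit vector in a unitary representation of $F\rtimes\Aut(F)$, fixed by the stabiliser of $b$ in $\Aut(F)$. Then $\langle au,u\rangle$ is the same real number for all primitive $a\in B$, and
\[
\big|\langle au,u\rangle-\|P_Fu\|^2\big|\le2^{-l/3}.
\]
\end{prop}

\begin{proof}
The first assertion holds as $\Aut(B)$ is transitive on the primitive elements of $B$. Let $a_1,\dots,a_N$ be a basis of $B$. Apply Lemma~\ref{contraction} to $\SAut(B)$ and $t_j=\rho_j(b)$. The change of basis in (N3) conjugates the elements in (ii) to $t_1$, and those in (iii) to $t_1t_2^{-1}$. We find that $\Lambda=\langle\SAut(B),\rho_1(b)\rangle$ is $9N$-Kazhdan.

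Now apply the lemma to this $\Lambda$ and $t_j=a_j\in F$. The elements in (ii) and (iii) are primitive in $B$, so the hypotheses hold, and $\Gamma=F\rtimes\Lambda$. Since $F$ is normal and $\Lambda$ fixes $u$, we have $P_\Gamma u=P_Fu=P_F\mu u$. Therefore
\[
0\le\|\mu u\|^2-\|P_Fu\|^2\le(1476N)^2(3/4)^N .
\]
The result follows from~\eqref{avg}, as $(1476N)^2(3/4)^N+2^{1-N}\le2^{-l/3}$ for $N=l-1\ge599$.
\end{proof}

\begin{thm}\label{key}
Let $F$ be free of rank $l\ge600$. Let $W$ be a complex representation of $F$ with finite image and of dimension $d\le2^{l^2/40}$, such that $W\circ\alpha\cong W$ for all $\alpha\in\Aut(F)$. Then every irreducible constituent $\pi$ of $W$ satisfies $|\pi(F)|\le d^{4/l}$.
\end{thm}

\begin{proof}
Let $\cO$ be the $\Aut(F)$-orbit of the isomorphism class of $\pi$, and let $D=\dim\pi$. Then $|\cO|D\le d$. Characters $\chi$ will be normalised by $\chi(1)=1$. Put $k=\lceil l/2\rceil$, $\delta=2^{-l/3}$ and $b=a_1$, and define $\Aut(F)$-invariant functions
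\[
\tau=\frac1{|\cO|}\sum_{\pi'\in\cO}\chi_{\pi'},\qquad f=\frac1{|\cO|}\sum_{\pi'\in\cO}|\chi_{\pi'}|^2 .
\]
The image of $\C[F]$ in the representations of $\cO$ is $M=\bigoplus_{\cO}\mathrm{End}(\pi')$, of dimension at most $d^2$. It has the inner product $\tau(y^*x)$, and $\Aut(F)$ acts on it by unitary algebra automorphisms.

Let $M_k\le M$ be the span of the image of $F_k$. Its minimal central idempotents $z_\sigma$ correspond to irreducible representations $\sigma$ of $F_k$, of dimensions $d_\sigma$. The weights $w_\sigma=\tau(z_\sigma)$ sum to $1$. We shall estimate $\sum w_\sigma d_\sigma^{-2}$ from both sides.

\step1 We claim that $f(b)\le D^{-2}+\delta$.

Give $\C[F]$ the form $\langle g,h\rangle=f(h^{-1}g)$ and divide by its radical. With $F$ acting by left multiplication, this is a unitary representation of $F\rtimes\Aut(F)$, and $\Aut(F)$ fixes the vector $1$. The number $\|P_F1\|^2$ is the mean of $f$ over the finite image of $F$, which is $D^{-2}$ by orthogonality of characters. Proposition~\ref{gap} proves the claim.

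\step2 We claim that $\sum w_\sigma d_\sigma^{-2}\le D^{-2}+3\delta$.

Let $F$ act on $M$ by conjugation. The vector $b\in M$ is fixed by the stabiliser of $b$, and $\|P_Fb\|^2=f(b)$ by Schur's Lemma. By Proposition~\ref{gap}, $\langle aba^{-1},b\rangle\le D^{-2}+2\delta$ for primitive $a\in B_1$. Let $\mu$ be the average of the subproducts of $a_2,\dots,a_k$. By~\eqref{avg},
\[
\|P_{F_k}b\|^2\le\|\mu\cdot b\|^2\le D^{-2}+2\delta+2^{1-k}.
\]
For $g\in F_k$ we have $\|P_{F_k}g\|^2=\sum w_\sigma|\chi_\sigma(g)|^2$, and this function of $g$ is $\Aut(F_k)$-invariant. Let $\mu_k$ be the average of the subproducts $g_e$ of $a_1,\dots,a_k$. Since $\sigma\otimes\bar\sigma$ has a fixed vector, $\mu_k^*\mu_k$ has trace at least $1$ on it. So the mean of $|\chi_\sigma(g_e^{-1}g_{e'})|^2$ over $e,e'$ is at least $d_\sigma^{-2}$. Summing with weights $w_\sigma$ gives $\sum w_\sigma d_\sigma^{-2}\le\|P_{F_k}b\|^2+2^{-k}$, and the claim follows.

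\step3 We claim that $\sum w_\sigma d_\sigma^{-2}\ge d^{-4/l}$.

Put $t=l-k$ and consider the linear map
\[
\Theta\colon M_k^{\otimes(t+1)}\to M,\qquad u_0\otimes\dots\otimes u_t\mapsto u_0a_{k+1}u_1\cdots a_lu_t .
\]
For $g,g'\in F_k$ and $j>k$, the automorphism $a_j\mapsto ga_jg'$ acts on $M$ and fixes $M_k$. Using these automorphisms, and multiplication on either side in $M$, we see that $\ker\Theta$ is preserved by left and right multiplication by $F_k$ in each tensor factor. So $\ker\Theta$ is a two-sided ideal. It follows that $\prod_id_{\sigma_i}^2\le\dim M\le d^2$ whenever
\[
w(\sigma_0,\dots,\sigma_t)=\|z_{\sigma_0}a_{k+1}z_{\sigma_1}\cdots a_lz_{\sigma_t}\|^2
\]
is non-zero. Summing over the indices successively from the two ends shows that $w$ is a probability distribution, all of whose one-variable marginals are $(w_\sigma)$. Hence $(t+1)\sum w_\sigma\log d_\sigma^2\le\log d^2$. As $t+1\ge l/2$, Jensen's inequality proves the claim.

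\step4 We claim that some member of $\cO$ is irreducible on $F_k$.

Since $d^{-4/l}\ge2^{-l/10}$, Steps 2 and 3 give $D^2\le2^{1+l/10}$. The dimension of the commutant of $\pi'(F_k)$ is at most the trace of $\mu_k^*\mu_k$ on $\pi'\otimes\bar\pi'$. By Step 1 the mean of these traces over $\cO$ is at most
\[
D^2\big(f(b)+2^{-k}\big)\le1+2\delta D^2<2 .
\]
This proves the claim. All members of $\cO$ have isomorphic images, so we may assume that $\pi|_{F_k}$ is irreducible.

\step5 Let $I\supseteq\{1,\dots,k\}$. Multiplying each $\pi(a_j)$ with $j\notin I$ by an arbitrary element of $\pi(F_I)$ produces members of $\cO$, which are pairwise non-isomorphic by Schur's Lemma. So $|\pi(F_I)|^{l-|I|}\le d$, and
\[
|\pi(F_I)|\le d^{4/l}\le2^{l/10}\qquad\text{if }|I|\le3l/4 .
\]
Start from $I=\{1,\dots,k\}$, and keep adding an index which enlarges $\pi(F_I)$. Each addition at least doubles the order, so the process stops after at most $l/10$ additions. At that point $\pi(F_I)=\pi(F)$ and $|I|\le3l/4$.
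\end{proof}

\section{Subgroups with invariant conjugacy class}

\begin{lem}\label{random}
Let a finite non-abelian group $S$ act faithfully and transitively on $Y$. For $v\in S$ let $M(v)$ be the maximum, over $z,z'\in Y$, of the probability that a uniformly random conjugate of $v$ sends $z$ to $z'$. Then the mean of $M$ over $S$ is less than $0.8$.
\end{lem}

\begin{proof}
Write the normalised permutation character as $\sum w_\sigma\chi_\sigma$. The probability that two independent conjugates of $v$ agree at $z$ does not depend on $z$. It is therefore at least $M(v)^2$, and averaging over $z$ shows that it equals $\sum w_\sigma|\chi_\sigma(v)|^2$. Its mean over $v$ is $\sum w_\sigma(\dim\sigma)^{-2}$. All orbits of $[S,S]$ on $Y$ have at least two points, so the linear characters have total weight at most $\frac12$. Hence the mean of $M^2$ is at most $\frac12+\frac18<0.8^2$.
\end{proof}

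\begin{thm}\label{subgroups}
Let $n\ge1000$ and let $H\le F_n$ have index at most $2^{n^2/200}$. If $\alpha(H)$ is conjugate to $H$ for every $\alpha\in\Aut(F_n)$, then $H=N_r$ for some $r$.
\end{thm}

\begin{proof}
If $H$ contains $[F_n,F_n]$, then it is normal, hence characteristic, and so it is some $N_r$. Suppose that it does not. Then the permutation representation on $X=F_n/H$ has an irreducible constituent $\pi$ with non-abelian image $S$. By Theorem~\ref{key}, $|S|\le2^{n/50}$. The group $S$ acts faithfully and transitively on $Y=(\ker\pi)\backslash X$, and $\pi(H)$ fixes a point of $Y$.

After reordering the basis, $\pi(a_1),\dots,\pi(a_q)$ generate $S$ for some $q\le n/50$. Every homomorphism $\psi\colon F_n\to S$ which agrees with $\pi$ on $F_q$ has the form $\pi\circ\alpha$ with $\alpha\in\Aut(F_n)$. So $\psi(H)$ fixes a point of $Y$. We shall find a $\psi$ for which this fails.

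Let $x\in X$ be the coset $H$, and put $k=\lceil n/2\rceil$, so that $k-q\ge0.48n$. Call $j\in\{k,\dots,n-1\}$ \emph{slow} if $|F_{j+1}x|<2^{k-q}|F_jx|$. At most $n/96$ of these indices are not slow, so at least $0.48n$ are slow. For slow $j$, the sets $ga_{j+1}F_jx$, with $g$ a subproduct of $a_{q+1},\dots,a_k$, cannot be pairwise disjoint. Hence $H$ contains an element
\[
h_j=u_j\,a_{j+1}^{-1}v_ja_{j+1}\,u_j',
\]
where $u_j,u_j'\in F_j$ and $v_j$ is primitive in $\langle a_{q+1},\dots,a_k\rangle$.

If $\psi(a_{q+1}),\dots,\psi(a_k)$ are independent and uniform in $S$, then each $\psi(v_j)$ is uniform. By Lemma~\ref{random} we can fix these values so that the mean of $M(\psi(v_j))$ over the slow $j$ is at most $0.8$. The product of these numbers is then at most $0.8^{0.48n}$.

Now choose $\psi(a_{k+1}),\dots,\psi(a_n)$ independently and uniformly, and let $y\in Y$. For slow $j$ the element $\psi(h_j)$ is determined by $\psi|_{F_{j+1}}$. Given $\psi|_{F_j}$, it fixes $y$ with probability at most $M(\psi(v_j))$. So the probability that $\psi(H)$ fixes some point of $Y$ is at most $2^{n/50}\,0.8^{0.48n}<1$. This is the required contradiction.
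\end{proof}

\section{Twist groups with finite image}\label{secfinite}

\begin{prop}\label{bounded}
Let $n\ge1000$ and $m\le2^{n^2/200}$. Let $\psi\colon\Aut(F_n)\to\GL_m(\R)$ be a representation under which every twist group of corank at least $4$ has finite image. Then $\psi(\SAut(F_n))$ preserves a positive definite quadratic form.
\end{prop}

\begin{proof}
Partition $\{1,\dots,n\}$ into sets $I_1,I_2,I_3$, indexed modulo $3$, whose sizes differ by at most one. Let $K_i$ be generated by the $\rho_j(w)$ and $\lambda_j(w)$ with $j\in I_i$ and $w\in F_{I_{i+1}}$.

\step1 We describe the groups generated by the $K_i$.

Put $C=F_{I_2\cup I_3}$, and let $\rho$ range over the homomorphisms $\rho_j|_C$ and $\lambda_j|_C$ with $j\in I_1$. Their images commute; let $R$ be the product of these images. By~\eqref{ident}, $K_2$ normalises $R$, and conjugates $\rho(a_s)$ to $\rho(a_sa_t)$ for $s\in I_2$ and $t\in I_3$. So $\langle K_1,K_2\rangle=RK_2$, and this group has finite image. The same holds for the other two pairs.

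Conjugating $\rho_j(a_t)$ and $\lambda_j(a_t)$ by $K_3$, we also obtain the Nielsen generators with both indices in $I_1$. By symmetry, $K_1,K_2,K_3$ generate $\SAut(F_n)$.

Let $Y$ be the symmetric space of positive definite forms on $\R^m$. The fixed sets $Y_i$ of the $K_i$ are complete totally geodesic submanifolds, and each $Y_{ij}=Y_i\cap Y_j$ is non-empty.

\step2 We claim that $\|P_{K_i}P_{K_j}-P_{\langle K_i,K_j\rangle}\|\le\frac15$ on the tangent space at any point of $Y_{ij}$.

By cyclic symmetry and by taking adjoints, we may assume that $(i,j)=(1,2)$. The complexified tangent space $W$ is the space of symmetric bilinear forms, on which all of $\Aut(F_n)$ acts linearly. By~\eqref{ident}, the isomorphism class of the representation $W\circ\rho$ of $C$ is invariant under $\Aut(C)$. The rank $l$ of $C$ is at least $0.66n$, so $\dim W\le2^{n^2/100}\le2^{l^2/40}$. Put $k=|I_2|$. By Theorem~\ref{key}, every irreducible constituent $\pi$ of $W\circ\rho$ has
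\[
|\pi(C)|\le2^{0.061n}\le2^{k/4}.
\]

Let $\alpha\in K_2$ be the random automorphism $a_s\mapsto a_sw_s$ for $s\in I_2$. Here the $w_s\in F_{I_3}$ are independent, and uniform modulo a finite index normal subgroup killed by all the $W\circ\rho$. Adjoin the elements $\pi(a_sw_s)$ one at a time. As long as the group generated so far does not contain $\pi(F_{I_3})$, the next element enlarges it with probability at least $\frac12$. There can be at most $k/4$ enlargements. If the final group contains $\pi(F_{I_3})$, then it is $\pi(C)$. By Hoeffding's inequality, $\pi(\alpha F_{I_2})\ne\pi(C)$ has probability at most $e^{-k/8}$. Decomposing $W\circ\rho$ orthogonally into irreducibles, we get the operator inequality
\[
\mathbb E\big(P_{\rho(\alpha F_{I_2})}-P_{\rho(C)}\big)\le e^{-k/8}.
\]

Projections belonging to different $\rho$ commute. We have $P_{\alpha K_1\alpha^{-1}}=\prod_\rho P_{\rho(\alpha F_{I_2})}$ and $P_R=\prod_\rho P_{\rho(C)}$, so
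\[
P_{\alpha K_1\alpha^{-1}}\le P_R+\sum_\rho\big(P_{\rho(\alpha F_{I_2})}-P_{\rho(C)}\big).
\]
Let $v$ be a unit vector fixed by $K_2$ and orthogonal to the vectors fixed by $RK_2$. Then $P_Rv=0$, and $\|P_{K_1}v\|^2=\mathbb E\langle P_{\alpha K_1\alpha^{-1}}v,v\rangle\le ne^{-k/8}\le\frac1{25}$. This proves the claim.

\step3 Let $x\in Y_i$ and let $x'$ be its projection to $Y_j$. We claim that $d(x',Y_{ij})\le\frac14d(x,x')$.

Let $o$ be the projection of $x$ to $Y_{ij}$. We may assume that $o,x,x'$ are distinct. Their triangle has a right angle at $x'$, and by Step 2 an angle at least $\arccos\frac15$ at $o$. As $Y$ is CAT(0), the angles of the Euclidean comparison triangle are at least as large. The sine rule gives $d(o,x')\le d(x,x')/\sqrt{24}$, as required.

\step4 Let $x\in Y_{13}$ and $\delta=d(x,Y_2)$. By Step 3 the projection of $x$ to $Y_2$ is within $\delta/4$ of both $Y_{12}$ and $Y_{23}$. So there is $x_1\in Y_{12}$ with $d(x,x_1)\le\frac54\delta$ and $d(x_1,Y_3)\le\frac12\delta$. Repeating this with the indices rotated gives a Cauchy sequence, whose limit lies in $Y_1\cap Y_2\cap Y_3$.
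\end{proof}

\begin{cor}\label{finite}
Let $n\ge1000$ and $m\le2^{n^2/200}$. If the twist groups of corank $4$ have finite image under $\phi\colon\Out(F_n)\to\Out(F_m)$, then $\phi$ has finite image.
\end{cor}

\begin{proof}
By Proposition~\ref{bounded} the image in $\GL_m(\Z)$ is finite. The kernel of $\Out(F_m)\to\GL_m(\Z)$ is residually torsion-free nilpotent~\cite{BL} (see also~\cite{BW}), so each of its non-trivial finitely generated subgroups maps onto $\Z$. By property (T), no finite index subgroup of $\Out(F_n)$ does.
\end{proof}

\section{Trees of lifts}\label{sectrees}

In this section we attach a canonical tree to a suitable group of polynomially growing outer automorphisms. Throughout, $H$ is a finitely generated free group.

\begin{dfn}
A \emph{germ} $K\germ G$ is a homomorphism to $G$ from a finite index subgroup of $K$, two being identified if they agree on a smaller such subgroup. We say that a germ fixes a point, or commutes with something, if the image of some representative does.
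\end{dfn}

Roots in $H$ are unique. So a germ $K\germ H$ is trivial, cyclic or non-abelian independently of the representative, and two representatives agree wherever both are defined.

\begin{lem}\label{free}
Let $f_1,\dots,f_t\colon K\germ H$ be non-abelian germs with $t\ge1$ and $f_i\ne f_{i+1}$, and let $k_1,\dots,k_t$ be non-zero integers. Then $w\mapsto f_1(w)^{k_1}\cdots f_t(w)^{k_t}$ is not identically $1$ on any finite index subgroup of $K$.
\end{lem}

\begin{proof}
Embed $H$ in $\SL_2(\C)$. Pass to a finite index subgroup of $K$ on which $(f_1,\dots,f_t)$ has connected Zariski closure $G\le\SL_2(\C)^t$. Each projection of $G$ is onto. So the projection to coordinates $i,i+1$ is either everything or the graph of an inner automorphism, which is non-trivial as $f_i\ne f_{i+1}$. In neither case do the two coordinates commute identically.

As $G$ is irreducible, there is a $w$ with $[f_i(w),f_{i+1}(w)]\ne1$ for all $i<t$ and $f_1(w)\neq 1$. By Baumslag's lemma~\cite{Bau}, a product of sufficiently high powers of elements of a free group is non-trivial if consecutive elements do not commute. So the word is non-trivial at a high power of $w$.
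\end{proof}

\begin{dfn}
An extension $1\to H\to E\to P\to1$, together with a finitely generated normal subgroup $K$ of $P$, is \emph{admissible} if
\begin{itemize}
\item[(a)] $P$ has property (T);
\item[(b)] no non-trivial germ $K\germ\Z$ is invariant under a finite index subgroup of $P$;
\item[(c)] every element of $K$ induces a polynomially growing outer automorphism of $H$.
\end{itemize}
\end{dfn}

If $P=K\rtimes Q$, then (b) follows from (a), since an invariant germ would extend to a finite index subgroup of $P$. Fix an admissible extension, and write $\bar e$ for the image in $P$ of $e\in E$. The group $E$ acts on germs $s\colon K\germ E$ by $(e\cdot s)(k)=e\,s(\bar e^{-1}k\bar e)\,e^{-1}$.

\begin{dfn}
A \emph{lift} is a germ $s\colon K\germ E$ with $\overline{s(k)}=k$. It is \emph{periodic} if its stabiliser in $E$ maps onto a finite index subgroup of $P$. The graph $\cF$ has the lifts as vertices. It has an edge from $s$ to the pointwise product $fs$, with \emph{label} $f$, whenever $f\colon K\germ H$ is a non-abelian germ whose image commutes with that of $s$.
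\end{dfn}

The group $E$ acts on $\cF$ preserving orientations. Every lift fixes itself. The image of the label of an edge lies in the stabiliser $H_s$ of its initial vertex $s$.

\begin{lem}\label{forest}
The graph $\cF$ is a forest. An edge is determined by its label, and has trivial stabiliser in $H$. The only lift fixing an edge is its terminal vertex.
\end{lem}

\begin{proof}
Non-abelian subgroups of $H$ have trivial centraliser. So at most one lift commutes with a given label, and no non-trivial element of $H$ fixes a label. A reduced cycle would now contradict Lemma~\ref{free}. The lift $fs$ fixes both $s$ and itself, and two lifts fixing an edge differ by elements of its $H$-stabiliser.
\end{proof}

A \emph{$K$-splitting} is a free splitting of $H$ to which the action of the preimage in $E$ of a finite index subgroup of $K$ extends. Each of its edges is fixed by a unique lift, called an \emph{edge lift}. The group $E$ permutes the $K$-splittings and the edge lifts.

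\begin{lem}\label{maximal}
If $H$ has rank at least two, there is a $K$-splitting $T$ such that every edge lift fixes an edge of $T$, and every vertex group $H_v$ of $T$ is elliptic in every $K$-splitting.
\end{lem}

\begin{proof}
A $K$-splitting exists by Theorem~\ref{BFH}(2). We suppress vertices of valence two. The number of $H$-orbits of edges is then bounded, and we choose $T$ to maximise it.

An edge of a free splitting partitions $\partial H$ into two non-empty clopen sets. Two such partitions \emph{cross} if all four intersections are non-empty. Recall (see~\cite{DD,SS}) that a partition crosses only finitely many $H$-translates of another, and that finitely many $H$-orbits of pairwise non-crossing partitions form the edges of a canonically associated free splitting.

Let $T'$ be a $K$-splitting. If an edge of $T$ crosses an edge of $T'$, then by the finiteness just recalled the two have the same edge lift. If an edge of $T'$ crosses no edge of $T$, then adding its orbit to $T$ gives a $K$-splitting, so by maximality it is already an edge of $T$. This proves the first assertion.

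If an edge of $T$ crosses no edge of $T'$, then its orbit can be added to $T'$, so its edge lift fixes a point of $T'$. Hence, for the preimage of a suitable finite index subgroup of $K$, all edge stabilisers of $T$ are elliptic in $T'$. By~\cite[Proposition 2.2]{GL}, $T$ then has a refinement whose vertex stabilisers are elliptic in $T'$, and each of whose edge stabilisers fixes an edge of $T$ or of $T'$. This refinement is a $K$-splitting, so it equals $T$.
\end{proof}

In particular the edge lifts form finitely many $H$-orbits, and so they are periodic. Moreover $E$ permutes the non-trivial vertex groups of $T$, since these are the maximal subgroups of $H$ which are elliptic in all $K$-splittings.

\begin{prop}\label{component}
All periodic lifts lie in one component of $\cF$.
\end{prop}

\begin{proof}
We induct on the rank of $H$. If it is at most one, then two periodic lifts differ by a germ $K\germ H$ invariant under a finite index subgroup of $P$, so they are equal by (b). Let the rank be at least two, and take $T$ as in Lemma~\ref{maximal}.

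\step1 We claim that all edge lifts lie in one component $\mathcal T$.

It is enough to prove this for the edges at one vertex $v$ of $T$. If $V=H_v$ is trivial, their lifts coincide. Otherwise let $E_V$ be the normaliser of $V$ in $E$. It is an extension of a finite index subgroup $P_V\le P$ by $V$, and is admissible for $K\cap P_V$.

An edge lift with values in $E_V$ fixes $v$ and some edge of $T$, hence an edge at $v$. Conversely, the lifts of the edges at $v$ take values in $E_V$. So $E_V$ permutes these lifts. They form finitely many $V$-orbits, and are therefore periodic for $E_V$. As $V$ is a proper free factor of $H$, the claim follows by induction. Note that $E$ preserves $\mathcal T$.

\step2 We claim that every periodic lift $s$ fixes a vertex of $\mathcal T$.

If $H_s=1$, then the stabiliser of $s$ in $E$ has property (T), so it fixes a vertex, and it contains the image of $s$. Otherwise $s$ commutes with some $h\in H\smallsetminus\{1\}$. If $h$ is elliptic, then it fixes a unique vertex, which $s$ fixes too. If $h$ is hyperbolic, then $s$ acts on its axis by translations, and a lift of the form $k\mapsto h^{-\lambda(k)}s(k)$ fixes the axis pointwise. By Lemma~\ref{forest} this lift is the terminal vertex of every edge of the axis, which is absurd.

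\step3 We claim that $s\in\mathcal T$.

If $s$ fixes an edge, this follows from Lemma~\ref{forest}. Otherwise $s$ fixes a unique vertex $s_0\in\mathcal T$, and we may assume $s\ne s_0$. Write $s=gs_0$. Then $g$ takes values in $H_{s_0}$. This group is a free factor of $H$, hence finitely generated, so it commutes with $s_0$. Thus $g$ is a non-trivial germ of a homomorphism. The stabiliser of $s$ in $E$ fixes $s_0$, and hence $g$. By (b), $g$ is not cyclic. So $g$ labels an edge from $s_0$ to $s$.
\end{proof}

\begin{dfn}
For $H$ of rank at least two, let $T(K)$ be the minimal $H$-invariant subtree of the component containing the edge lifts. Let $\cC(K)$ be the set of labels of its edges.
\end{dfn}

These objects depend only on $K$ and its preimage in $E$. The set $\cC(K)$ is $E$-invariant, and $H$ acts on it freely with finitely many orbits. It is empty exactly when some lift commutes with $H$, that is, when $K$ has finite image in $\Out(H)$.

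\begin{lem}\label{restriction}
Let $K_0\le K$, and suppose that the preimage of $K_0$ also comes from an admissible extension. Suppose that every $f\in\cC(K)$ is trivial or non-abelian on $K_0$. Then restriction of lifts maps $T(K)$ onto $T(K_0)$, and $\cC(K_0)$ consists of the non-trivial restrictions of the elements of $\cC(K)$.
\end{lem}

\begin{proof}
We may assume that $T(K)$ is not a point. Restriction collapses the edges whose labels become trivial, and sends the other edges to edges. So the image is an $H$-invariant subtree. As $T(K)$ is a $K_0$-splitting, the terminal vertices of its edges restrict to edge lifts. Hence the image contains $T(K_0)$.

Conversely, let $e$ be an edge of $T(K)$ which is not collapsed, with initial vertex $s$. Any edge with the same restricted label also starts at $s$, because distinct vertex groups intersect trivially. By minimality, the path from $s$ to some translate $hs$ begins with $e$. The image of this path crosses the image of $e$ exactly once. Its endpoints have non-trivial stabilisers in $H$, so they lie in $T(K_0)$. Therefore so does the image of $e$.
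\end{proof}

\section{Gluing germs and the main result}\label{secmain}

Let $A$ be a finitely generated free group. Call $f\colon A\germ H$ \emph{equivariant} if for every $\alpha$ in some finite index subgroup of $\Aut(A)$ there is $\beta\in\Aut(H)$ with $f\alpha=\beta f$. The germs $f^g=f\circ c_g$ for $g\in A$, and the restrictions of $f$ to free factors, are then equivariant too. If $A$ has rank at least $6$, an equivariant germ is trivial or non-abelian, by condition (b) for $A\rtimes\Aut(A)$.

We take $f$ to be defined on a characteristic subgroup $A'$ of finite index. For $u\in A'$ and $c^N\in A'$ with $N\ge1$ we have
\begin{equation}\label{expand}
f\big((uc)^N\big)=f(u)\,f^{c}(u)\cdots f^{c^{N-1}}(u)\,f(c^N).
\end{equation}

\begin{lem}\label{injective}
Let $A$ have rank at least $12$. An equivariant germ $f\colon A\germ H$ which is non-trivial on some proper free factor is injective.
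\end{lem}

\begin{proof}
Let $N=|A:A'|$. Suppose that $A=B*\langle c\rangle$ and $f(c^N)=1$. Equivariance under $c\mapsto uc$ shows that~\eqref{expand} is trivial for $u$ in a finite index subgroup of $B$. It is a positive word in trivial or non-abelian germs, so $f|_B$ is trivial by Lemma~\ref{free}.

It follows that $f(c^N)\ne1$ for some primitive $c$, and that if this holds for one element of a basis then it holds for all. By (N1) it holds for every primitive element. So $f$ is non-abelian on every free factor of rank at least $6$.

Write $A=B*C$ with both ranks at least $6$, and let $x_1,\dots,x_t$ be a basis of $C$. Suppose that $\gamma\in\ker f$ does not lie in $B$, and write it in reduced form as
\[
\gamma=g_0x_{i_1}^{\epsilon_1}g_1\cdots x_{i_s}^{\epsilon_s}g_s,\qquad g_j\in B,\quad \epsilon_j=\pm1 .
\]
The group $B^{2t}$ acts on $A$ by fixing $B$ and sending $x_i\mapsto u_i^{-1}x_iv_i$. For $\alpha$ in a finite index subgroup of $B^{2t}$ we have $f(\alpha\gamma)=1$.

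As in~\eqref{expand}, $f(\alpha\gamma)$ is a word of length $2s$ in non-abelian germs on $B^{2t}$. Each of them is some $f^p$, with $p$ a prefix of $\gamma$, applied to one coordinate. By Lemma~\ref{free} two consecutive letters cancel. Consecutive letters involve different coordinates, unless they flank the $g_j$ in a subword $x_i^{\epsilon}g_jx_i^{-\epsilon}$, where $g_j\ne1$. In that case cancellation means that $f^p=f^{pg_j}$ on $B$.

If $\gamma\in C$ there is no such subword. So $f$ is injective on $C$. Applying this to other decompositions, we see that $f$ is injective on every conjugate of $B$. But then $f^p|_B=f^{pg_j}|_B$ makes $g_j$ centralise a finite index subgroup of $B$, which is impossible. Hence $\ker f\le B$, and so $\ker f=1$.
\end{proof}

The next proposition needs no bound on the rank of $H$.

\begin{prop}\label{cover}
Let $F=F_n$ with $n\ge20$, and let $\phi\colon\Out(F)\to\Out(H)$ be a homomorphism under which a twist group of corank $4$ has infinite image. Then there are a finite index subgroup $\Gamma\le\Aut(F)$ with $\Gamma F=\Aut(F)$, and an isomorphism $H\cong\Gamma\cap F$, under which $\phi$ is the outer action of $\Gamma/(\Gamma\cap F)=\Out(F)$.
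\end{prop}

\begin{proof}
The rank of $H$ is at least two. Let $1\to H\to E\to\Out(F)\to1$ be the pullback of $\Aut(H)$ along $\phi$. We need to embed $E$ in $\Aut(F)$, over $\Out(F)$, with finite index.

\step1 Let $A=F_I$ have rank at least $6$ and corank at least $3$, and let $i,j\notin I$ be distinct. Let $K$ be $\rho_i(A)$ or $\rho_i(A)\times\rho_j(A)$. We claim that the restriction of $E$ to $P=K\rtimes\Aut(A)\le\Out(F)$ is admissible.

By Theorem~\ref{T} only (c) needs proof. Suppose that $1,2,3\notin I$. Fix $w\in A$ and put $\Psi(x)=\phi\big(\rho_1(w)^{x_1}\rho_2(w)^{x_2}\rho_3(w)^{x_3}\big)$ for $x\in\Z^3$. By (N3), the seven elements $\Psi(x)$ with $x\in\{0,1\}^3\smallsetminus\{0\}$ are conjugate. Let $\cL$ be the finite set of attracting laminations of these elements and their inverses. For some $N\ge1$, the group $\Psi(N\Z^3)$ fixes every member of $\cL$. By Theorem~\ref{BFH}(1), the quadratic form
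\[
q(x)=\sum_{\Lambda\in\cL}\ell_\Lambda\big(\Psi(Nx)\big)^2
\]
takes one value on the seven vectors. Every quadratic form satisfies
\[
q(e_1+e_2+e_3)=\sum_{s<t}q(e_s+e_t)-\sum_sq(e_s),
\]
so this value is $0$. Hence $\phi(\rho_i(w))$ grows polynomially. A product of commuting polynomially growing elements grows polynomially, which proves the claim.

\step2 For $F=B*\langle a\rangle$ with $A\le B$, regard the elements of $\cC(\rho_{B,a}(A))$ as germs $A\germ H$. We claim that the resulting set $\cC_A$ does not depend on $(B,a)$.

Two commuting non-trivial subgroups of $H$ generate a cyclic group. So every label for $\rho_i(A)\times\rho_j(A)$ factors through one of the two projections. Apply Lemma~\ref{restriction} to the two factors and to the diagonal. It shows that the set of labels for $\rho_i\rho_j$ is the union of those for $\rho_i$ and for $\rho_j$. By (N3) the three sets consist of the same finite number of $H$-orbits, so they are equal.

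Thus, for a given basis, the set does not depend on $i\notin I$. A move changing an entry outside $I$ involves at most two of the indices outside $I$, and leaves $\rho_l|_A$ unchanged for a third index $l$. The claim follows from (N2).

Since $\cC_A$ has finitely many $H$-orbits, each $f\in\cC_A$ is equivariant. More precisely, for $\alpha$ in a finite index subgroup of $\Aut(A)$ there is $e\in E$ above $\alpha$ with $f\alpha=c_ef$.

\step3 Call a free factor of $F$ \emph{medium} if its rank lies between $12$ and $n-4$. We claim that for medium $A$ the elements of $\cC_A$ are injective, and that for medium $A\le A^+$ restriction is a bijection $\cC_{A^+}\to\cC_A$.

By Lemma~\ref{restriction}, each element of $\cC_A$ is the non-trivial restriction of a label on a factor of rank one larger. That label is injective by Lemma~\ref{injective}. So Lemma~\ref{restriction} shows that $\cC_{A^+}\to\cC_A$ is defined and onto.

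Suppose that $f,f'\in\cC_{A^+}$ agree on $\langle c,x,y\rangle$, where $c,x,y$ belong to a basis of $A^+$. Let $C$ be generated by the elements of this basis other than $c$. For $u$ in a finite index subgroup of $C$, the automorphism $\alpha\colon c\mapsto uc$ satisfies $f\alpha=c_ef$ and $f'\alpha=c_{e'}f'$ with $e,e'$ above $\alpha$. Both $e$ and $e'$ commute with the non-abelian germ $f|_{\langle x,y\rangle}$, so $e=e'$. Hence $f((uc)^N)=f'((uc)^N)$. By~\eqref{expand} and Lemma~\ref{free}, $f|_C=f'|_C$.

Varying the triple, and then the basis by moves, we find that $f$ and $f'$ agree on every proper free factor of $A^+$. So, for $g$ in their domain, $f(g)^{-1}f'(g)$ commutes with $f|_C$. Thus $f=f'$, and the claim is proved.

\step4 Let $\cC$ be the set of families $(f_A)$, with $f_A\in\cC_A$ for all medium $A$, which are compatible with restriction. We claim that each projection $\cC\to\cC_A$ is a bijection.

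For an ordered basis $\mathbf a$, let $A(\mathbf a)$ be generated by its first $12$ entries. If $\mathbf a$ and $\mathbf a'$ differ by a move, then $A(\mathbf a)$ and $A(\mathbf a')$ lie in a common medium factor. Step 3 then gives a bijection $\cC_{A(\mathbf a)}\to\cC_{A(\mathbf a')}$. It does not depend on the common factor, since free factors intersect in a free factor.

Along a relation as in (N1), all the $A(\mathbf a)$ lie in one factor of rank $16\le n-4$, so the composite bijection is the identity. Hence each element of one $\cC_{A(\mathbf a)}$ extends uniquely to a consistent family $(f_{\mathbf a})$. By (N2), $f_{\mathbf a}$ depends only on $A(\mathbf a)$. Any two factors of rank $12$ in a medium factor $A^+$ are related by moves within $A^+$, so the corresponding germs are restrictions of one element of $\cC_{A^+}$. This proves the claim. By hypothesis, $\cC$ is non-empty.

\step5 We identify the elements of $\cC$ with injective germs $F\germ H$.

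Let $\widehat E$ be the group of pairs $(e,\alpha)\in E\times\Aut(F)$ with equal images in $\Out(F)$. By~\eqref{ident} it acts on $\cC$, through the maps $\cC_A\to\cC_{\alpha A}$ given by $f_A\mapsto c_ef_A\alpha^{-1}$. The subgroup $H\times1$ acts freely with finitely many orbits. So the stabiliser of $f\in\cC$ is the graph of a homomorphism $\sigma_f\colon\Gamma_f\to E$ over $\Out(F)$, where $\Gamma_f$ has finite index in $\Aut(F)$.

For $g$ in the domain of $f_A$, the pair $(f_A(g),c_g)$ fixes $f_A$, and hence $f$. So the restriction of $\sigma_f$ to $\Gamma_f\cap F$ is a germ $F\germ H$ extending all the $f_A$. We denote it by $f$ as well. It is equivariant, and so injective by Lemma~\ref{injective}. Consequently $\sigma_f$ is injective, and $F$ acts freely on $\cC$ by $f\mapsto f^g$. Note that $\sigma_{f^g}(\alpha)=\sigma_f(c_g\alpha c_g^{-1})$.

Suppose that this action of $F$ is transitive. Given $e\in E$, choose $\alpha$ with $(e,\alpha)\in\widehat E$. After changing $\alpha$ by an inner automorphism, $(e,\alpha)$ fixes $f$. So $\sigma_f$ is an isomorphism, and $\Gamma=\Gamma_f$ is as required. It remains to derive a contradiction from the assumption that $f,f'\in\cC$ lie in different $F$-orbits.

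\step6 We associate a left coset $R(B,a)$ of $B$ to each decomposition $F=B*\langle a\rangle$.

Choose a medium $A\le B$. The edges of $T(\rho_{B,a}(A))$ correspond to the elements of $\cC$. The lift $s_f=\sigma_f\circ\rho_{B,a}$ commutes with $f_A$, so it is the initial vertex of the edge $f$. By the last identity in~\eqref{ident}, the terminal vertex is $s_{f^{a^{-1}}}$. Also $s_{f^g}=s_f$ for $g\in B$.

It follows that the edges $f^g$ with $g\in F$ form a subtree, which we call the \emph{tile} of $f$. It is the image of the Bass--Serre tree with vertex set $F/B$, in which the edge $g$ joins $gB$ to $ga^{-1}B$. The map from this tree is injective on edges, and so it is an isomorphism onto the tile.

The tiles of $f$ and $f'$ share no edge. Let $R(B,a)\in F/B$ be the vertex of the first which is closest to the second. It does not depend on $A$. Indeed, an inclusion of medium factors induces an isomorphism of trees respecting the labelling by $\cC$, and any two medium factors in $B$ are joined by a chain of inclusions.

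The pairs $(B,a)$ and $(gBg^{-1},gag^{-1})$ give the same twist groups in $\Out(F)$, and hence the same trees. The edge called $f^x$ for the first pair is called $f^{xg^{-1}}$ for the second. Together with $\rho_{B,ua}=\rho_{B,a}$, this gives
\begin{equation}\label{R}
R(gBg^{-1},gag^{-1})=R(B,a)g^{-1},\qquad R(B,uav)=R(B,a)\quad\text{for }u,v\in B .
\end{equation}

\step7 For a basis $\mathbf a$ put $R_i=R(B_i,a_i)$. We claim that $\bigcap_iR_i$ is a single point $z(\mathbf a)$, which is unchanged by the moves $a_i\mapsto a_ia_j^{\pm1}$.

By~\eqref{R}, the move $a_i\mapsto a_ia_j^{-1}$ changes only $R_j$, say to $R_j'$. Take a medium $A\le B_i\cap B_j$. On $A$, the new $\rho_j$ is the old $\rho_i\rho_j$. So $T(\rho_i(A)\times\rho_j(A))$ maps onto the three trees which define $R_i$, $R_j$ and $R_j'$.

In this tree each element of $\cC$ labels two edges, one through each projection. The two edges of $f$ start at $s_f=\sigma_f\circ(\rho_i\times\rho_j)$, and end at $s_{f^{a_i^{-1}}}$ and $s_{f^{a_j^{-1}}}$. Moreover $s_{f^g}=s_f$ for $g\in B_i\cap B_j$. So the edges of the $f^g$ again form a subtree, and so do those of the $f'^g$.

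The shortest path from the first subtree to the second starts at some $s_{f^x}$. Its images in the three trees use no edge of the tile of $f$, so $x\in R_i\cap R_j\cap R_j'$. Since the move does not change $B_i\cap B_j$, we get
\[
R_i\cap R_j=x(B_i\cap B_j)=R_i\cap R_j' .
\]
The cosets $R_i$ span subtrees of the Cayley tree of $\mathbf a$. They intersect pairwise, so they have a common point, which is unique as $\bigcap B_i=1$. The claim follows.

\step8 Put $z=z(\mathbf a)$ and $L_i=R(B_i,a_i^{-1})$. Step 7, applied to the basis with $a_i$ inverted, shows that $L_i$ meets $\bigcap_{l\ne i}R_l=z\langle a_i\rangle$. So $L_i=za_i^{k_i}B_i$ for some $k_i\in\Z$. Applied to the basis with both $a_i$ and $a_j$ inverted, it shows that $L_i$ meets $L_j$. If $k_i\ne0$, then every reduced word in $a_i^{k_i}B_i$ begins with $a_i^{\pm1}$. Hence at most one $k_i$ is non-zero, and we may assume that $L_i=R_i$ for all $i\ne1$.

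The basis $c_{a_1}(\mathbf a)$ is obtained from $\mathbf a$ by moves $a_i\mapsto a_ia_1^{\pm1}$ and inversions of the $i$th entry, with $i\ne1$. Throughout this process, for each $i\ne1$, the factor $B_i$ is unchanged and the $i$th entry stays in $B_ia_i^{\pm1}B_i$. By~\eqref{R} and the equality $L_i=R_i$, the inversions change none of the cosets. By Step 7 the other moves do not change $z$. So $z(c_{a_1}(\mathbf a))=z$. But~\eqref{R} gives $z(c_{a_1}(\mathbf a))=za_1^{-1}$. This contradiction completes the proof.
\end{proof}

\begin{thm}\label{main}
Let $n\ge1000$ and $m\le2^{n^2/200}$, and let $\phi\colon\Out(F_n)\to\Out(F_m)$ be a homomorphism with infinite image. Then $m=r^n(n-1)+1$ for some $r\ge1$ coprime to $n-1$, and $\phi$ is conjugate to $\phi_r$. In particular $\phi$ is injective.
\end{thm}

\begin{proof}
By Corollary~\ref{finite}, Proposition~\ref{cover} applies. It identifies $F_m$ with $H=\Gamma\cap F_n$, a subgroup of index $(m-1)/(n-1)$. Since $\Gamma$ normalises $H$ and $\Gamma F_n=\Aut(F_n)$, the conjugacy class of $H$ is invariant under $\Aut(F_n)$. By Theorem~\ref{subgroups}, $H=N_r$ for some $r$. Now $\Gamma/N_r$ splits the sequence~\eqref{seq}, so $r$ is coprime to $n-1$ by~\cite{BV2}, and $\phi$ is the embedding associated with this splitting.

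It remains to see that all splittings are conjugate under $F_n/N_r$, that is, that $H^1(\Out(F_n);F_n/N_r)=0$. Let $V=H_1(F_n;\Z)$. Satoh~\cite{Sat} proved that $H_1(\Out(F_n);V^*)\cong\Z_{n-1}$ for $n\ge4$, and $H_0(\Out(F_n);V^*)=0$. As $F_n/N_r=\mathrm{Hom}(V^*,\Z_r)$, the universal coefficient theorem identifies our group with $\mathrm{Hom}(\Z_{n-1},\Z_r)=0$.
\end{proof}

\subsection{The functions $\beta$ and $\gamma$}

Kielak~\cite{Kie} introduced the least $m\ne n$ for which $\Out(F_n)$ has a homomorphism to $\Out(F_m)$ with infinite image, denoted $\beta(n)$, and the least $m\ne n$ for which it has an embedding, denoted $\gamma(n)$. He gave quadratic lower bounds for both, and left open whether they agree.

\begin{cor}\label{betagamma}
Let $n\ge1000$, and let $p$ be the least prime not dividing $n-1$. Then
\[
\beta(n)=\gamma(n)=p^n(n-1)+1 .
\]
\end{cor}

\begin{proof}
The prime $p$ is the least $r>1$ coprime to $n-1$. If $p\ge11$, then by Bonse's inequality $p^2$ is less than the product of the smaller primes, which divides $n-1$. So $p\le\sqrt n$ in all cases, and $p^n(n-1)+1\le n^{1+n/2}\le2^{n^2/200}$. Theorem~\ref{main} gives the lower bound, and $\phi_p$ gives the upper bound.
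\end{proof}

Two matters are left open. We have not treated $n<1000$, and have not tried to optimise this constant. Secondly, the embeddings from non-abelian covers show that some bound on $m$ is needed in Theorem~\ref{main}, but we do not know whether it can be taken doubly exponential in $n$.

\begin{thebibliography}{99}\small

\bibitem{ALS} J.~Aramayona, C.~J. Leininger and J.~Souto, Injections of mapping class groups, \emph{Geom. Topol.} 13 (2009).

\bibitem{BCFLS} L.~Babai, G.~Cooperman, L.~Finkelstein, E.~Luks and \'A.~Seress, Fast Monte Carlo algorithms for permutation groups, \emph{J. Comput. System Sci.} 50 (1995).

\bibitem{BL} H.~Bass and A.~Lubotzky, Linear-central filtrations on groups, \emph{Contemp. Math.} 169 (1994).

\bibitem{Bau} G.~Baumslag, On generalised free products, \emph{Math. Z.} 78 (1962).

\bibitem{BFH1} M.~Bestvina, M.~Feighn and M.~Handel, The Tits alternative for $\Out(F_n)$ I: Dynamics of exponentially-growing automorphisms, \emph{Ann. of Math.} 151 (2000).

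\bibitem{BFH2} M.~Bestvina, M.~Feighn and M.~Handel, The Tits alternative for $\Out(F_n)$ II: A Kolchin type theorem, \emph{Ann. of Math.} 161 (2005).

\bibitem{BP} O.~V. Bogopol'skii and D.~V. Puga, On the embedding of the outer automorphism group $\Out(F_n)$ of a free group of rank $n$ into the group $\Out(F_m)$ for $m>n$, \emph{Algebra Logika} 41 (2002).

\bibitem{Bri} M.~R. Bridson, The rhombic dodecahedron and semisimple actions of $\Aut(F_n)$ on CAT(0) spaces, \emph{Fund. Math.} 214 (2011).

\bibitem{BV1} M.~R. Bridson and K.~Vogtmann, Homomorphisms from automorphism groups of free groups, \emph{Bull. London Math. Soc.} 35 (2003).

\bibitem{BV2} M.~R. Bridson and K.~Vogtmann, Abelian covers of graphs and maps between outer automorphism groups of free groups, \emph{Math. Ann.} 353 (2012).

\bibitem{BW} M.~R. Bridson and R.~D. Wade, Actions of higher-rank lattices on free groups, \emph{Compos. Math.} 147 (2011).

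\bibitem{DD} W.~Dicks and M.~J. Dunwoody, \emph{Groups acting on graphs}, Cambridge University Press, 1989.

\bibitem{DJ} J.~Dymara and T.~Januszkiewicz, Cohomology of buildings and their automorphism groups, \emph{Invent. Math.} 150 (2002).

\bibitem{EJ} M.~Ershov and A.~Jaikin-Zapirain, Property (T) for noncommutative universal lattices, \emph{Invent. Math.} 179 (2010).

\bibitem{FP} E.~Formanek and C.~Procesi, The automorphism group of a free group is not linear, \emph{J. Algebra} 149 (1992).

\bibitem{Ger} S.~M. Gersten, A presentation for the special automorphism group of a free group, \emph{J. Pure Appl. Algebra} 33 (1984).

\bibitem{GH} V.~Guirardel and C.~Horbez, Measure equivalence rigidity of $\Out(F_N)$, arXiv:2103.03696.

\bibitem{GL} V.~Guirardel and G.~Levitt, JSJ decompositions of groups, \emph{Ast\'erisque} 395 (2017).

\bibitem{Han1} L.~Hanany, Representations of $\Aut(F_n)$ and the baby Wiegold conjecture, arXiv:2612.18979.

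\bibitem{Han2} L.~Hanany, Relative virtual indicability of automorphism groups of free groups, arXiv:2612.18966.

\bibitem{KKN} M.~Kaluba, D.~Kielak and P.~W. Nowak, On property (T) for $\Aut(F_n)$ and $\SL_n(\Z)$, \emph{Ann. of Math.} 193 (2021).

\bibitem{KNO} M.~Kaluba, P.~W. Nowak and N.~Ozawa, $\Aut(\mathbb F_5)$ has property (T), \emph{Math. Ann.} 375 (2019).

\bibitem{Khr} D.~G. Khramtsov, Outer automorphisms of free groups, in \emph{Group-theoretic investigations} (Russian), Sverdlovsk, 1990.

\bibitem{Kie} D.~Kielak, Outer automorphism groups of free groups: linear and free representations, \emph{J. London Math. Soc.} 87 (2013); arXiv:1103.1624.

\bibitem{Sat} T.~Satoh, Twisted first homology groups of the automorphism group of a free group, \emph{J. Pure Appl. Algebra} 204 (2006).

\bibitem{SS} P.~Scott and G.~A. Swarup, Splittings of groups and intersection numbers, \emph{Geom. Topol.} 4 (2000).

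\end{thebibliography}

\end{document}
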